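\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\PP{{\mathbb P}}\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}\def\cP{{\mathcal P}}\def\cQ{{\mathcal Q}}\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}\def\cY{{\mathcal Y}}\def\cM{{\mathcal M}}
\def\Sym{\mathrm{Sym}}\def\Hom{\mathrm{Hom}}\def\Gr{\mathrm{Gr}}

\title{Log canonical centres and points of noncommutative projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
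We study two-sided ideals in quantizations of a projective log symplectic manifold $X$ with $H^{>0}(X,\cO_X)=0$. We prove that if the degeneracy divisor is log canonical, then $X$ has a quantization in which all log canonical centres deform flatly and the minimal ones stay commutative. For $X=\PP^n$ we deduce that every algebra in the corresponding irreducible component of deformations of the polynomial ring has a curve of point modules, and has factor rings deforming all the centres. This extends to every even dimension the curve of points that Artin, Tate and Van den Bergh attached to a quantum plane, and gives a noncommutative form of Bondal's conjecture for these components. The construction also applies to Hilbert schemes of points on elliptic quantum planes.
\end{abstract}

\section{Introduction}

The study of noncommutative projective planes rests on the discovery by Artin, Tate and Van den Bergh \cite{ATV} that such a plane contains a commutative curve, which parameterizes its point modules. In the semi-classical limit this is the cubic on which the Poisson bivector vanishes.

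In higher dimension Bondal \cite{Bon} proposed that the same role is played by the degeneracy loci
\[
D_{2k}(\sigma)=\{x\in X:\ \operatorname{rank}\sigma_x\le 2k\}
\]
of a Poisson structure $\sigma$. He conjectured that $\dim D_{2k}(\sigma)\ge 2k+1$ when $X$ is Fano and $2k<\dim X$; see \cite{Pol}, \cite{GP}, \cite{DPPT} for results in this direction. On the noncommutative side one then expects a deformation of the polynomial ring to have a curve of point modules, and larger factor rings corresponding to the higher loci.

This expectation does not follow from its Poisson counterpart. Willwacher \cite{Wil} showed that a zero of a Poisson structure need not deform to a character of its Kontsevich quantization. Homological regularity does not suffice either, since there are quadratic Artin--Schelter regular algebras without point modules \cite{Van}. Point modules have been found in explicit families, such as skew polynomial rings \cite{BDL} and the Feigin--Odesskii algebras (see \cite{CKS}); the deformations of $\PP^3$ are described in \cite{Pym}. We know of no existence theorem in arbitrary dimension that does not start from explicit relations.

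In this paper we consider generically nondegenerate Poisson structures whose degeneracy divisor $D$ has log canonical singularities. Our main result is that if $X$ is projective and $H^{>0}(X,\cO_X)=0$, then there is a quantization of $X$ in which every log canonical centre of $(X,D)$ is cut out by a two-sided ideal with flat quotient. The quotient is commutative for the minimal centres, and for at least one centre of positive dimension (see Theorem \ref{main}). Among the centres there is, for every $k$, a subvariety of $D_{2k}(\sigma)$ of dimension at least $2k+1$ (see Proposition \ref{centres}).

For $\PP^n$ we pass from one quantization to all of them. Take any irreducible component of the space of quadratic deformations of the polynomial ring whose tangent cone contains a bracket as above. We show that \emph{every} algebra in this component has a curve of point modules, and has factor rings with the Hilbert functions of all the centres (see Theorem \ref{poly}). No knowledge of the relations is needed. The theorem covers all the components found by Matviichuk, Pym and Schedler by smoothing toric structures \cite{MPS1}, whose quantizations are studied in \cite{MPS2}.

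Our starting point was the work of Hua and Polishchuk \cite{HP}. They describe the symplectic leaves of two families of elliptic Poisson varieties: projective spaces with the Feigin--Odesskii brackets, and the Hilbert schemes of Nevins and Stafford \cite{NS}. It is natural to ask how much of this stratification survives quantization. We return to the two families in Sections \ref{ex1} and \ref{ex2}.

The method is to quantize a birational model of $X$ instead of $X$ itself. We show that a dlt model of $(X,D)$ is an orbifold with normal crossing boundary. There the formality theorem of Calaque and Van den Bergh \cite{CV} gives a star product by logarithmic operators, and these preserve the ideals of all strata. The vanishing theorems of Ambro and Fujino then allow us to push the ideals down to $X$. Two of the auxiliary arguments adapt known ideas. The proof of Proposition \ref{model} is modelled on Namikawa's theory of Poisson deformations of symplectic singularities \cite{Nam}, and Lemma \ref{stokes} is a variant of the argument with positive currents in \cite[Sec.\ 3]{DPPT}.

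We do not prove Bondal's conjecture, or its noncommutative form, in general. Both generic nondegeneracy and log canonicity are used to construct the model. In particular, our results say nothing about $\PP^n$ with $n$ odd.

\section{Log symplectic manifolds and their crepant models}

The purpose of this section is to construct the birational model and to study its strata. We work over $\CC$ and use the terminology of \cite{KM} and \cite{Kol} for singularities of pairs.

\subsection{Log canonical centres}

Let $X$ be a connected smooth projective variety of even dimension $n>0$, and let $\sigma$ be a Poisson structure with $\sigma^{n/2}\neq 0$. We denote by $D$ the anticanonical divisor of zeros of $\sigma^{n/2}$, and by $\Omega=\sigma^{-1}$ the symplectic form on $X\setminus D$.

\begin{definition}
We call $\sigma$ an \emph{lc log symplectic structure} if the pair $(X,D)$ is log canonical. A \emph{centre} is the image in $X$ of a divisor of discrepancy $-1$ over $(X,D)$.
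\end{definition}

There are finitely many centres, and they include the components of $D$. The divisor $D$ is reduced, so the closed form $\Omega$ has simple poles. Hence it is logarithmic along the smooth locus of $D$.

We recall two results that will be used repeatedly.

\begin{theorem}[Theorem 1.5 of \cite{GKKP}]\label{ext}
Let $(Z,B)$ be a log canonical pair and $\rho:\widetilde Z\to Z$ a log resolution. Let $\widetilde B$ be the largest reduced divisor contained in the preimage of the non-klt locus. Then the sheaves $\rho_*\Omega^p_{\widetilde Z}(\log\widetilde B)$ are reflexive.
\end{theorem}

For a dlt pair $(Y,B)$ with $B$ reduced, a \emph{stratum} is $Y$ itself or an irreducible component of an intersection of components of $B$.

\begin{theorem}[Ambro, Fujino; Theorem 6.3 of \cite{Fuj}]\label{van}
Let $(Y,B)$ be a projective dlt pair with $B$ reduced, and let $f:Y\to X$ be a morphism to a projective variety.
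\begin{enumerate}
\item[(1)] The support of a nonzero local section of $R^if_*\omega_Y(B)$ contains the generic point of the image of a stratum.
\item[(2)] For $L$ ample and $j>0$ one has $H^j(X,R^if_*\omega_Y(B)\otimes L)=0$.
\end{enumerate}
\end{theorem}

In \cite{Fuj} the pair has simple normal crossings. The dlt case follows, since there is a log resolution $g:Y_1\to Y$, which is an isomorphism at the generic points of all strata, with $Rg_*\omega_{Y_1}(g^{-1}_*B)=\omega_Y(B)$ (see \cite[Theorem 2.87]{Kol}).

\subsection{The orbifold model}

\begin{prop}\label{model}
Let $\sigma$ be an lc log symplectic structure on $X$. There is a projective birational morphism $f:Y\to X$, which is an isomorphism over $X\setminus D$, such that $E=f^{-1}(D)_{red}=\sum E_i$ has the following properties.
\begin{enumerate}
\item[(1)] The pair $(Y,E)$ is $\QQ$-factorial and dlt, and $K_Y+E=f^*(K_X+D)\sim 0$.
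\item[(2)] If a stratum maps into a centre $W$, then it lies in a component $E_i$ that maps into $W$.
\item[(3)] The variety $Y$ has quotient singularities, and $E$ has simple normal crossings on the associated smooth Deligne--Mumford stack $\cY$.
\item[(4)] The bivector $\sigma$ lifts to a nondegenerate section of $\bigwedge^2T_\cY(-\log E)$. Every local vector field on $X$ tangent to $D$ lifts to a section of $T_\cY(-\log E)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a log resolution $Y_0\to X$ which is an isomorphism over $X\setminus D$, and on which the preimage of every centre is a divisor. Let $E^0$ be the reduced preimage of $D$. The $(K_{Y_0}+E^0)$-minimal model program over $X$ ends with a pair satisfying (1), see \cite[Theorem 1.34]{Kol}. Discrepancies strictly increase along the loci modified by this program \cite[Lemma 3.38]{KM}, so $Y\dashrightarrow Y_0$ is an isomorphism at the generic point of every stratum. On $Y_0$ the preimage of a centre is a union of components of $E^0$. This gives (2).

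By Theorem \ref{ext}, $\Omega$ is logarithmic on $(Y_0,E^0)$, hence at the generic points of $E$. By (1), $\Omega^{n/2}$ generates $\omega_Y(E)$. Thus $\Omega$ is a nondegenerate logarithmic form on the normal crossing locus of any cover of $Y$ that is \'etale in codimension one.

To prove (3), fix a point $y$ lying on exactly the components $E_1,\ldots,E_l$, with $l\geq 1$. Their classes generate a finite subgroup of the \'etale local class group at $y$. Let $(Y',y')$ be the corresponding abelian cover of the germ $(Y,y)$. It is \'etale over the smooth locus of $Y$, and the preimages $E_i'$ are Cartier divisors $\{e_i=0\}$. The pair $(Y',E')$ is dlt and each $(Y',E_i')$ is plt. In particular $Y'$ is Cohen--Macaulay. By adjunction \cite[Theorems 4.16, 4.19]{Kol}, the generically reduced complete intersection
\[
S'=\{e_1=\ldots=e_l=0\}
\]
is normal and klt. It suffices to show that $S'$ is smooth at $y'$, since then $Y'$ is smooth and the $e_i$ are part of a coordinate system.

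Let $T=(\CC^*)^l$, with coordinates $u_i$. We consider near $(y',1)$ the space
\[
Q=\{u_1e_1=\ldots=u_le_l\}\subset Y'\times T,\qquad t=u_1e_1:Q\to\CC .
\]
The map $t$ is flat, with normal central fibre $Q_0=S'\times T$, so $Q$ is normal. The other fibres are open subsets of $Y'\setminus E'$, and hence are smooth. On the locus where $t$ is smooth, $\Omega^1_{Q/\CC}$ is the pull-back of $\Omega^1_{Y'}(\log E')$, by the relations $d\log e_i=-d\log u_i$. So $\Omega$ gives a relative symplectic form there. By normality its inverse extends to a Poisson bracket on $Q$, for which $t$ is central.

The vector field $\xi=\sum u_i\partial/\partial u_i$ preserves this bracket and satisfies $\xi(t)=t$. Therefore $\iota_\xi\Omega$ is a closed $1$-form on the smooth locus of $Q_0$. By Theorem \ref{ext} it extends to a resolution $\rho$ of $Q_0$. Since $Q_0$ has rational singularities, $R^1\rho_*\CC=0$. So near our point $\xi|_{Q_0}$ is the Hamiltonian vector field of a holomorphic function. Extend this function to a function $h$ on $Q$. The derivation $\xi-\{h,\cdot\}$ vanishes along $Q_0$, and so
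\[
\partial=t^{-1}\bigl(\xi-\{h,\cdot\}\bigr)
\]
is a holomorphic vector field on $Q$ with $\partial(t)=1$. Its flow identifies the germ of $Q_0$ with a germ of a nearby fibre. Hence $Q_0$ is smooth, which proves (3).

The first assertion of (4) now follows from the second paragraph. If $v$ is tangent to $D$, then $\iota_v\Omega$ is logarithmic on $\cY$ by Theorem \ref{ext}. Hence so is $v$.
\end{proof}

\subsection{Poisson geometry of the strata}\label{strata}

From now on we assume that $H^i(X,\cO_X)=0$ for $i>0$. Since $Y$ has rational singularities, $Rf_*\cO_Y=\cO_X$, and the same vanishing holds on $Y$. The centres are exactly the images of the strata other than $Y$. Forms and vector fields on a stratum are understood in the orbifold sense.

Let $S$ be a stratum, say a component of $\bigcap_{i\in I}E_i$. We denote by $\partial S$ the union of the smaller strata in it, and we call $S$ \emph{minimal} if $\partial S=\emptyset$. The bivector $\sigma$ restricts to a logarithmic Poisson structure $\sigma_S$ on $S$. The iterated residue of $\Omega^{n/2}$ is a generator $\nu$ of $\omega_S(\partial S)$.

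\begin{lemma}\label{stokes}
Let $r\ge1$, and assume that $\dim f(\partial S)\le 2r-2$. Then
\[
\sigma_S^r(df^*g_1,\ldots,df^*g_{2r-1},\cdot)=0
\]
for all local functions $g_i$ on $X$. If $S$ is minimal, then $\sigma_S=0$.
\end{lemma}

\begin{proof}
Set $Z=f(\partial S)$ and embed $X$ into a large projective space. Choose a linear subspace $\Lambda_0$ of codimension $2r-1$ disjoint from $Z$. Its equations give a covering of $Z$ by $2r-1$ affine open sets. Their intersections have bases of Stein neighbourhoods in $X$, so the sheaf-theoretic restriction of $\cO_X^{an}$ to $Z$ has no cohomology in degree $2r-1$. As $H^{2r}(X,\cO_X)=0$, we get
\begin{equation}\label{Hc}
H^{2r}_c(Y\setminus f^{-1}Z,\cO)=H^{2r}_c(X\setminus Z,\cO)=0 .
\end{equation}

Average the currents of integration over linear subspaces $\Lambda$ close to $\Lambda_0$. This gives a smooth closed positive form $\Theta$ of bidegree $(2r-1,2r-1)$ that vanishes near $Z$. Let $\omega$ be the Fubini--Study form of a projective embedding of $Y$, and set $\Psi=f^*\Theta\wedge\omega$. The $(0,2r)$-form $\iota_{\sigma^r}\Psi$ on $\cY$ is $\bar\partial$-closed. By \eqref{Hc} it equals $\bar\partial\beta$, where $\beta$ vanishes near $f^{-1}Z$.

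The form $\alpha=\iota_{\sigma_S^r}\nu$ is a global logarithmic form on a projective orbifold, so it is closed. Since $\sigma$ is tangent to $S$ and $\beta$ vanishes near $\partial S$, Stokes' theorem gives
\[
\int_S\bar\alpha\wedge\alpha\wedge\Psi=\pm\int_S\bar\alpha\wedge\nu\wedge\bar\partial\beta=0 .
\]
Up to a constant, the left side is an average of the integrals of the nonnegative forms $\bar\alpha\wedge\alpha\wedge\omega$ over the subvarieties $S\cap f^{-1}\Lambda$. So $\alpha$ restricts to zero on these subvarieties, for almost all $\Lambda$ near $\Lambda_0$. We may assume that $\dim f(S)\ge 2r-1$, as otherwise there is nothing to prove. Then the irreducible variety of pairs $(y,\Lambda)$ with $y\in S$ and $f(y)\in\Lambda$ dominates the Grassmannian. It follows that $\alpha\wedge df^*g_1\wedge\ldots\wedge df^*g_{2r-1}$ vanishes identically, which is the first assertion.

If $S$ is minimal, the same computation with $r=1$ and $\Psi=\omega^2$ gives $\alpha=0$.
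\end{proof}

Local equations $e_i$ of the $E_i$, $i\in I$, define logarithmic vector fields
\[
z_i=\sigma(d\log e_i,\cdot)|_S
\]
on $S$. We will use three of their properties. A different choice of $e_i$ changes $z_i$ by a Hamiltonian vector field of $\sigma_S$. The commutator $[z_i,z_j]$ is Hamiltonian, since $\{\log e_i,\log e_j\}$ is a regular function. Finally, by nondegeneracy of $\sigma$, the $z_i$ and the Hamiltonian vector fields span the tangent space at every point of $S\setminus\partial S$.

\begin{prop}\label{centres}
\begin{enumerate}
\item[(1)] For $0\le 2k<n$ there is a centre $W\subset D_{2k}(\sigma)$ with $\dim W\ge 2k+1$.
\item[(2)] Every minimal stratum is an abelian variety (possibly a point).
\item[(3)] There is a centre of positive dimension which is either a curve or the image of a minimal stratum.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $S$ be smallest among the strata whose image is not contained in $D_{2k}(\sigma)$. Then $f(\partial S)\subset D_{2k}(\sigma)$. If we had $\dim f(\partial S)\le 2k$, then Lemma \ref{stokes} with $r=k+1$ would show that $\sigma^{k+1}$ vanishes on $f(S)$. So some stratum in $\partial S$ has image of dimension at least $2k+1$.

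(2) By Lemma \ref{stokes} we have $\sigma_S=0$. Hence the $z_i$ are global commuting vector fields that span the tangent bundle. The stabilizers therefore act trivially on tangent spaces, so the coarse space is smooth. A projective manifold with a transitive commutative group of automorphisms is an abelian variety.

(3) Since $H^n(X,\cO_X)=0$, the divisor $D$ is nonzero. Let $S\subset E$ be smallest among the strata that $f$ does not contract to a point. Then $f(\partial S)$ is finite. We have to exclude the case where $\partial S\ne\emptyset$ and $\dim f(S)\ge2$.

Let $g:S\to\widetilde W$ be the Stein factorization of $f|_S$. By Lemma \ref{stokes} with $r=1$, the Hamiltonian vector fields of $\sigma_S$ are tangent to the fibres of $g$. Hence the $z_i$ induce globally defined commuting derivations of $g_*\cO_S=\cO_{\widetilde W}$. Let $G\subset\operatorname{Aut}^0(\widetilde W)$ be the Zariski closure of the group generated by their flows. It is connected and commutative.

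The local flows of the $z_i$ and of the Hamiltonian vector fields are transitive on $S\setminus\partial S$. So $g(S\setminus\partial S)$ lies in a single $G$-orbit, whose complement is finite. The finite set $g(\partial S)$ is invariant, hence fixed by $G$. As $G$ acts faithfully on a finite order neighbourhood of a fixed point, it is an affine group. The orbits of a commutative affine group are affine. But the complement of a dense affine open subset of a projective variety of dimension at least two is infinite. This is a contradiction.
\end{proof}

\section{Quantization of log canonical centres}

In this section we prove the main result. We first quantize $\cY$ together with all its strata, then show that the minimal strata stay commutative, and finally descend to $X$. We keep the assumptions of Section \ref{strata}.

\subsection{Logarithmic quantization}

A \emph{Poisson line bundle} on $X$ is a line bundle $L$ together with a Poisson bracket of degree zero on $\bigoplus_{m\in\ZZ}L^m$ extending that of $\cO_X$. One can always take $L=\cO_X$ with a central generator. By a \emph{quantization} of a graded sheaf of Poisson algebras we mean a graded sheaf of $\CC[[\hbar]]$-algebras with flat and $\hbar$-adically complete components, which reduces modulo $\hbar$ to the given sheaf, and in which $\hbar^{-1}[\cdot,\cdot]$ reduces to the given bracket.

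For a Lie algebroid $\cT$ over a sheaf of rings $\cO$ one has the sheaves of dg Lie algebras
\[
T_{poly}^\cT=\bigoplus_{j\ge0}{\textstyle\bigwedge^j}\cT[1-j],\qquad
D_{poly}^\cT=\bigoplus_{j\ge0}U(\cT)^{\otimes_\cO j}[1-j].
\]
The first has zero differential and the second has the Hochschild differential. We use the following extension of Kontsevich's formality theorem.

\begin{theorem}[Calaque--Van den Bergh \cite{CV}]\label{formality}
Let $\cT$ be a locally free Lie algebroid of finite rank on a ringed site over $\CC$. There is an isomorphism $T_{poly}^\cT\simeq D_{poly}^\cT$ in the homotopy category of sheaves of dg Lie algebras, which induces the Hochschild--Kostant--Rosenberg isomorphism on cohomology sheaves.
\end{theorem}

Fix a Poisson line bundle $L$ on $X$ and set $\cR=\bigoplus_m f^*L^m$.

\begin{prop}\label{logq}
The bracket extends to $\cR$, and $\cR$ has a quantization $\cB=\bigoplus\cB_m$ on $Y$ with the following property. For every union $Z$ of strata there is a graded two-sided ideal $\cB(Z)\subset\cB$, and locally on $Y$ there are $\CC[[\hbar]]$-linear isomorphisms $\cB_m\simeq\cR_m[[\hbar]]$ that identify all the $\cB_m(Z)$ with $\cI_Z\cR_m[[\hbar]]$.
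\end{prop}

\begin{proof}
Let $\cT$ be the sheaf on the \'etale site of $\cY$ of derivations of $\cR$ of degree zero that preserve the ideals of the $E_i$. It is a locally free Lie algebroid, an extension of $T_\cY(-\log E)$ by $\cO$. If $s$ is a local generator of $L$, then $s^{-1}\{s,\cdot\}$ is a vector field on $X$ preserving $\sigma$, hence tangent to $D$. So by Proposition \ref{model}(4) the bracket on $\cR$ is given by a section $\widehat\sigma$ of $\bigwedge^2\cT$ with $[\widehat\sigma,\widehat\sigma]=0$. Theorem \ref{formality} turns $\hbar\widehat\sigma$ into a Maurer--Cartan element of $\hbar R\Gamma(\cY,D_{poly}^\cT)[[\hbar]]$.

Let $D^+\subset D_{poly}^\cT$ be the dg Lie subalgebra given by $j\geq1$. The quotient complex is $\cO[1]$, and $H^{>0}(\cY,\cO)=0$. So the inclusion is bijective on the first and second hypercohomology groups, and up to gauge equivalence our element comes from $R\Gamma(\cY,D^+)$.

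The terms of $D^+$ are quasi-coherent and lie in nonnegative degrees. We apply Hinich's descent theorem \cite{Hin} to the preimage in $\cY$ of an affine covering of $Y$. It shows that such an element is given by star products on the members of the covering, together with gauge equivalences on the overlaps satisfying the cocycle condition. These glue the sheaves $\cR_m[[\hbar]]$ to a quantization $\cB$.

All the operators involved are built from sections of $U(\cT)$, and these preserve $\cI_Z\cR$. Hence the subsheaves $\cI_Z\cR_m[[\hbar]]$ form two-sided ideals, and they are preserved by the gluing.
\end{proof}

\subsection{The minimal strata}

We know that the bracket vanishes on a minimal stratum. The next lemma shows that no commutators appear at higher orders in $\hbar$ either.

\begin{lemma}\label{comm}
If $S$ is a minimal stratum, then $\cB_S=\cB_0/\cB_0(S)$ is commutative.
\end{lemma}

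\begin{proof}
Suppose not, and let $k\ge1$ be the largest integer for which $B=\cB_S/\hbar^k$ is commutative. Then $\hbar^{-k}[\cdot,\cdot]$ reduces to a nonzero bivector $\pi$ on the abelian variety $S$.

Let $B'$ be the sheaf $\cB_S/\hbar^{k+1}$ with the product $a\circ b=\frac12(ab+ba)$. The associator of this product is a double commutator, hence divisible by $\hbar^{2k}$. So $B'$ is a commutative square zero extension of $B$ by $\cO_S$, and we have the obstruction homomorphism
\[
o:H^1(S,B^\times)\to H^2(S,\cO_S).
\]

First we claim that $o$ vanishes on line bundles that are trivial modulo $\hbar$. By means of the exponential, this follows from the surjectivity of $H^1(\hbar B')\to H^1(\hbar B)$. After division by $\hbar$ this map becomes $H^1(B)\to H^1(B/\hbar^{k-1})$. It is surjective because $(S,B)$ is an abelian scheme over $\CC[\hbar]/\hbar^k$.

Now let $H$ be an ample line bundle on $Y$, and let $c\in H^1(S,\Omega^1_S)$ be the class of $H|_S$. Since $H^2(Y,\cO_Y)=0$, the transition functions of $H^j$ lift, order by order, to a cocycle with values in $\cB_0^\times$. Let $(g_{ab})$ be its image in $\cB_S^\times$, and let $M_j$ be its class in $H^1(S,B^\times)$. From $g_{ab}g_{bc}=g_{ac}$ we get in $B'$
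\[
g_{ab}\circ g_{bc}=g_{ac}\circ\Bigl(1-\tfrac12\hbar^k\,\pi(d\log g_{ab},d\log g_{bc})\Bigr).
\]
Thus $o(M_j)=-\frac12j^2\pi(c\cup c)$. The bundle $M_2\otimes M_1^{-2}$ is trivial modulo $\hbar$, so
\[
0=o(M_2)-2o(M_1)=-\pi(c\cup c).
\]
On an abelian variety, contraction with an ample class is an isomorphism $H^0(T_S)\to H^1(\cO_S)$, and $H^2(\cO_S)=\bigwedge^2H^1(\cO_S)$. Hence $\pi=0$, which is a contradiction.
\end{proof}

\subsection{Descent to $X$}

For a centre $W$ let $Z_W$ be the sum of the components $E_i$ that map into $W$. By Proposition \ref{model}(2), $Z_W$ contains every stratum that maps into $W$. In particular $f(Z_W)=W$.

\begin{lemma}\label{push}
One has $Rf_*\cO_Y(-Z_W)=\cI_W$. If $L$ is ample, then $H^j(X,\cI_W\otimes L^m)=0$ for $j,m>0$.
\end{lemma}

\begin{proof}
Clearly $f_*\cO_Y(-Z_W)=\cI_W$. The higher direct images are supported on $W$, because $Rf_*\cO_Y=\cO_X$. On the other hand $\cO_Y(-Z_W)\simeq\omega_Y(E-Z_W)$, and no stratum of the dlt pair $(Y,E-Z_W)$ maps into $W$. Both assertions now follow from Theorem \ref{van}.
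\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety with $H^i(X,\cO_X)=0$ for $i>0$. Let $\sigma$ be an lc log symplectic structure on $X$, and let $L$ be a Poisson line bundle. Then $\bigoplus L^m$ has a quantization $\cA=\bigoplus\cA_m$ with the following properties.
\begin{enumerate}
\item[(1)] For every centre $W$ there is a graded two-sided ideal $\cJ_W\subset\cA$ such that $\cA_W=\cA/\cJ_W$ is a quantization of $\bigoplus L^m|_W$. If $W\subset W'$, then $\cJ_{W'}\subset\cJ_W$.
\item[(2)] The degree zero part of $\cA_W$ is commutative for every minimal centre $W$, and for at least one centre of positive dimension.
\item[(3)] If $L$ is ample, then $A=\bigoplus_{m\ge0}H^0(X,\cA_m)$ is a flat deformation of the section ring of $L$. Its quotient by the global sections of $\cJ_W$ is a flat deformation of the quotient of the section ring by the ideal of $W$.
\end{enumerate}
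\end{theorem}

\begin{proof}
We set $\cA=f_*\cB$ and $\cJ_W=f_*\cB(Z_W)$.

Let $\cM$ be one of the sheaves $\cB_m$ or $\cB_m(Z_W)$, and let $U\subset Y$ be an open set with $H^1(U,\cM/\hbar)=0$. Then sections lift order by order, so $H^0(U,\cM)$ is flat and complete, with reduction $H^0(U,\cM/\hbar)$. By Lemma \ref{push} this applies to the preimage of any affine open subset of $X$. Thus $\cA$ is a quantization, and $\cJ_W/\hbar\to\cA/\hbar$ is the inclusion of the ideal of $W$. This proves (1).

If $L$ is ample, the same argument applies to $U=Y$ and $m>0$. Here the required vanishing for $\cB_m$ is Theorem \ref{van}(2) for $\omega_Y(E)\simeq\cO_Y$. In degree $0$ the algebra is $\CC[[\hbar]]$ and the ideal is zero. This proves (3).

Suppose that $W=f(S)$ for a minimal stratum $S$. Every minimal centre has this form. Since $S\subset Z_W$, there is a homomorphism $\cA_{W,0}\to f_*\cB_S$. It is injective, because $\cO_W\to f_*\cO_S$ is injective and $\cB_S$ has no $\hbar$-torsion. So $\cA_{W,0}$ is commutative by Lemma \ref{comm}.

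If $W$ is a curve, then $\cA_{W,0}$ is commutative as well. Otherwise the leading term of the commutator would be a nonzero alternating biderivation of a reduced curve. Now (2) follows from Proposition \ref{centres}(3).
\end{proof}

Combining this with Proposition \ref{centres}(1), we obtain a noncommutative form of Bondal's bound.

\begin{corollary}\label{ncB}
For every $k$ with $0\le 2k<n$, the quantization $\cA$ has a flat quotient that deforms a subvariety of $D_{2k}(\sigma)$ of dimension at least $2k+1$.
\end{corollary}

\begin{remark}
We do not claim that $\cA_0$ is the canonical quantization of $(X,\sigma)$, so there is no conflict with \cite{Wil}. In the next section we will see that for projective spaces it is enough to have one good quantization of each general bracket.
\end{remark}

\section{Example one: deformations of the polynomial ring}\label{ex1}

In this section we apply Theorem \ref{main} to $X=\PP^n$ and $L=\cO(1)$, with $n$ even. We set $V=H^0(\PP^n,\cO(1))$.

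\subsection{Components of the space of deformations}

Let $\Gr$ be the Grassmannian of subspaces $R\subset V\otimes V$ of dimension $\binom{n+1}2$, and set $A_R=T(V)/(R)$. Let $\cQ\subset\Gr$ be the locally closed subscheme over which the cubic part of $A_R$ is locally free of rank $\binom{n+3}3$. A flat graded deformation of the polynomial ring over $\CC[[\hbar]]$, with a choice of lifts of the generators, gives an arc in $\cQ$ through the point $R_0=\bigwedge^2V$.

Near $R_0$ the relations take the form $xy-yx=b(x\wedge y)$, with $b\in\Hom(\bigwedge^2V,\Sym^2V)$. Let $\cP$ be the cone in this vector space defined by the Jacobi identity. Its points are the quadratic Poisson brackets on $\Sym V$. Each of them induces a Poisson structure on $\PP^n$, for which $\cO(1)$ is a Poisson line bundle.

The following consequence of the formality theorem is due to Kontsevich (see \cite{Kon01}, \cite{Pym}). We recall the proof for convenience.

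\begin{lemma}\label{cone}
The completions of $\cP$ at $0$ and of $\cQ$ at $R_0$ are isomorphic, by a map that is the identity to first order in $b$.
\end{lemma}

\begin{proof}
The star product of \cite{Kon03} is $GL(V)$-equivariant, so for a quadratic bracket it preserves degrees. Applying it to the tautological bracket over $\widehat\cP$, we get a map $\widehat\cP\to\widehat\cQ$ which is the identity to first order. On the other hand, expand the identity $[x,[y,z]]+[y,[z,x]]+[z,[x,y]]=0$ in the basis of symmetrized cubic monomials of $A_R$. This gives equations on $\widehat\cQ$ whose initial forms are the equations of $\cP$. So $\cO(\cP)$ surjects onto $\operatorname{gr}\cO_{\cQ,R_0}$, and the composition $\cO(\cP)\to\operatorname{gr}\cO_{\cQ,R_0}\to\cO(\cP)$ is the identity. The assertion follows.
\end{proof}

The completion of an irreducible cone at its vertex is irreducible. Thus an irreducible component $\cP_1$ of $\cP$ determines a formal branch of $\cQ$ at $R_0$. We denote by $\cQ_1$ the Zariski closure of this branch in $\Gr$. It is the closure of an irreducible component of $\cQ$, and all components through $R_0$ arise in this way.

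\begin{lemma}\label{dense}
Let $\Sigma\subset\Gr$ be a closed subset. Assume that every bracket in a Zariski dense subset of $\cP_1$ is the tangent vector of an arc in $\Sigma\cap\cQ$ through $R_0$. Then $\cQ_1\subset\Sigma$.
\end{lemma}

\begin{proof}
We identify $\widehat\cQ$ with $\widehat\cP$. The tangent cone of $\Sigma\cap\cQ$ contains $\cP_1$. Hence so does the tangent cone of one of its formal branches $\Sigma'$, and $\dim\Sigma'\ge\dim\cP_1$. The branch $\Sigma'$ lies in the completion of some component of $\cP$. This component contains $\cP_1$, so it equals $\cP_1$. Comparing dimensions, we get $\Sigma'=\widehat\cP_1$.
\end{proof}

\subsection{Point modules and factor rings}

We call $\cP_1$ \emph{log canonical} if it contains a bracket that induces an lc log symplectic structure on $\PP^n$. Log canonicity is an open condition on a hypersurface of degree $n+1$, so such brackets then form a dense open subset of $\cP_1$. The variety $\cP_1$ is defined over $\overline\QQ$. We call a bracket \emph{very general} if it lies on no proper subvariety defined over $\overline\QQ$.

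Recall that a \emph{point module} is a cyclic graded right module $M$ with Hilbert series $1/(1-t)$. The linear forms that annihilate $M_0$ define a point $p(M)\in\PP^n$.

\begin{theorem}\label{poly}
Let $\cP_1$ be a log canonical component. Let $R$ be any point of $\cQ_1$ over an algebraically closed field containing $\CC$.
\begin{enumerate}
\item[(1)] The points $p(M)$, where $M$ runs over the point modules of $A_R$, form a closed subset of $\PP^n$ of dimension at least one.
\item[(2)] Let $W$ be any centre of a very general bracket in $\cP_1$. Then $A_R$ has a graded factor ring with the same Hilbert function as the homogeneous coordinate ring of $W$.
\end{enumerate}
\end{theorem}

\begin{proof}
For an lc bracket $b\in\cP_1$, let $A$ be the algebra of Theorem \ref{main}(3). We choose lifts $x\mapsto\tilde x$ of $V$ to $A_1$. This gives an arc in $\cQ$ with tangent vector $b$.

(1) Let $\Gamma_d(R)\subset(\PP^n)^d$ be the set of sequences in which every consecutive pair is a zero of $R$. Point modules correspond to points of $\varprojlim\Gamma_d(R)$, and $p(M)$ is the first term of the sequence \cite[Sec.\ 3]{ATV}. Let $C_d(R)$ be the image of $\Gamma_d(R)$ under the first projection. These closed sets decrease with $d$, so they stabilize. An inverse limit of a sequence of nonempty projective varieties is nonempty, so their stable value is the set of all $p(M)$.

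Let $\Sigma\subset\Gr$ be the set of $R$ such that every $C_d(R)$ meets every hyperplane defined over $\CC$. It is closed. A finite set cannot meet all these hyperplanes, so it suffices to prove that $\cQ_1\subset\Sigma$. By Lemma \ref{dense} we only need to show that the arc of $A$ lies in $\Sigma$. For this it is enough to consider a general hyperplane $\{\ell=0\}$.

Let $W$ be a centre of positive dimension for which $\cA_{W,0}$ is commutative. The hyperplane meets $W$ transversally at a smooth point $w$. Choose $x\in V$ with $x(w)\neq0$, and a smooth affine neighbourhood $U\subset W$ of $w$ on which $x$ does not vanish. The ring $C=\cA_{W,0}(U)$ is a flat and complete commutative deformation of $\cO(U)$. By Hensel's lemma, evaluation at $w$ lifts to a homomorphism $C\to\CC[[\hbar]]$ that kills $\tilde\ell\tilde x^{-1}$. Consider the right $A$-module
\[
M=\bigoplus_{m\ge0}\CC[[\hbar]]\otimes_C\cA_{W,m}(U).
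\]
Its component of degree $m$ is free of rank one with basis $1\otimes\tilde x^m$, and $M_0\tilde\ell=0$. Thus $M$ is a point module over $\CC[[\hbar]]$ with $p(M)\in\{\ell=0\}$, as required.

(2) Let $h$ be the Hilbert function in question. For each $d$, consider the collections of subspaces $J_m\subset V^{\otimes m}$, $m\le d$, of codimension $h(m)$, such that
\[
R\subset J_2,\qquad V\otimes J_m+J_m\otimes V\subset J_{m+1}.
\]
They form a projective scheme over $\Gr$. The intersection $\Sigma$ of the images of these schemes is closed. As in (1), it consists of those $R$ for which $A_R$ has a graded factor ring with Hilbert function $h$.

The conjugates of a very general bracket under $\operatorname{Aut}(\CC/\overline\QQ)$ are Zariski dense in $\cP_1$, and each of them has a centre with Hilbert function $h$. By Theorem \ref{main}(3) the corresponding arcs lie in $\Sigma$. It remains to apply Lemma \ref{dense}.
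\end{proof}

By Proposition \ref{centres}(1), the centres in (2) include, for each $k$ with $2k<n$, a subvariety of $D_{2k}$ of dimension at least $2k+1$. The corresponding factor ring has Gelfand--Kirillov dimension at least $2k+2$.

\begin{corollary}
Let $A$ be any flat graded deformation of $\CC[x_0,\ldots,x_n]$ over $\CC[[\hbar]]$ whose semi-classical limit induces an lc log symplectic structure on $\PP^n$. Then over the algebraic closure of $\CC((\hbar))$ the algebra $A$ has a curve of point modules.
\end{corollary}

\begin{proof}
By flatness and Nakayama's lemma, $A$ is quadratic. Its arc lies in some branch $\widehat\cP_1$ of $\cQ$. The component $\cP_1$ contains the tangent vector of the arc, so it is log canonical.
\end{proof}

\begin{remark}
A generically symplectic bracket of the form $\{x_i,x_j\}=\lambda_{ij}x_ix_j$ degenerates along the coordinate hyperplanes. So every component containing such a bracket is log canonical. These are the components studied in \cite{MPS1}. By \cite{Mat} they contain the log symplectic Feigin--Odesskii brackets. Note that Theorem \ref{poly} applies to all algebras in $\cQ_1$, including the quantizations that lie in $\cQ_1$ of special brackets which are not themselves log symplectic. For $n=2$ it recovers the curve of point modules of the Sklyanin algebras and of their degenerations.
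\end{remark}

\section{Example two: Hilbert schemes of points}\label{ex2}

Let $C\subset\PP^2$ be a smooth cubic with neutral element $o$. Nevins and Stafford \cite{NS} constructed a smooth projective family of Poisson varieties $(\PP^2_\eta)^{[N]}$, $\eta\in C$, the Hilbert schemes of $N$ points on elliptic quantum planes. By \cite[Sec.\ 4]{HP} their Poisson structures come from the moduli stack of complexes on $C$. For $\eta=o$ one gets the usual Hilbert scheme with the structure of Bottacin \cite{Bot}.

\begin{prop}
For $\eta=o$, and for all but finitely many $\eta\in C$, the variety $(\PP^2_\eta)^{[N]}$ satisfies the assumptions of Theorem \ref{main}, with $L=\cO$. For $\eta=o$ the centres are the closures $W_1\supset\ldots\supset W_N$ of the loci of reduced subschemes with exactly $1,\ldots,N$ points on $C$.
\end{prop}

\begin{proof}
Let $\eta=o$. The Hilbert scheme is rational, so $\cO$ has no higher cohomology. The Hilbert--Chow morphism is crepant, and the quotient map $(\PP^2)^N\to\Sym^N\PP^2$ is \'etale in codimension one. Both maps identify the symplectic forms on the locus of distinct points. So the pair $(X,D)$ has the same discrepancies as the quotient of the normal crossing pair $\bigl((\PP^2)^N,\sum pr_i^{-1}C\bigr)$ by the symmetric group. Hence it is log canonical. The centres of the quotient pair are the images of the strata, and their generic points correspond to reduced subschemes. This gives the description of the centres.

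Generic nondegeneracy, log canonicity and the vanishing of $H^{>0}(\cO)$ are open conditions in a smooth projective family. This gives the assertion for general $\eta$.
\end{proof}

\begin{corollary}
The Hilbert scheme $(\PP^2)^{[N]}$ has a quantization with a chain of two-sided ideals whose quotients are flat deformations of $W_1,\ldots,W_N$. The last quotient is a commutative deformation of the symmetric power $W_N=C^{(N)}$. For all but finitely many $\eta$, the variety $(\PP^2_\eta)^{[N]}$ has a quantization in which all centres deform flatly, and which has a commutative quotient of positive dimension.
\end{corollary}

\begin{remark}
It remains open whether every flat deformation of the polynomial ring in characteristic zero has a point module. By Lemma \ref{dense}, it would suffice to find one quantization with a point module for a general bracket in each component of $\cP$. For the components not treated here we lack a substitute for Proposition \ref{model}.
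\end{remark}

\end{document}
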